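\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}

\title{Regular subgraphs by counting matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Erd\H os--Sauer problem from 1975 asks how large the average degree of an $n$-vertex graph must be to force an $r$-regular subgraph. Chakraborti, Janzer, Methuku and Montgomery showed that $\min(Cr^2\log\log n,\,Cr\log(n/r))$ is enough. Their proof combines a random regularisation process, the algebraic method of Alon, Friedland and Kalai, the improved sunflower lemma and a regularisation lemma of Janzer and Sudakov. We give a short, self-contained proof that needs none of these. It rests on the observation that a bipartite graph with parts of size $t$ and more than $r^t$ perfect matchings has an $r$-regular subgraph.

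The same proof shows that average degree $Cr^2\log(\frac{\log n}{r})$ is enough when $r\leq\frac12\log n$. This confirms a conjecture of Chakraborti, Janzer, Methuku and Montgomery. Together with their constructions, it determines the answer up to an absolute constant factor for all $3\leq r\leq n/2$.
\end{abstract}

\section{Introduction}

Let $d(r,n)$ denote the least average degree that forces an $r$-regular subgraph in an $n$-vertex graph. The study of this function for fixed $r$ goes back to a 1975 question of Erd\H os and Sauer \cite{Erd75}, and R\"odl and Wysocka \cite{RW97} later asked for its behaviour when $r$ grows with $n$.

In 1985, Pyber \cite{Pyb85} proved that $d(r,n)=O(r^2\log n)$, building on an algebraic method of Alon, Friedland and Kalai \cite{AFK84}. Ten years later, Pyber, R\"odl and Szemer\'edi \cite{PRS95} showed that $d(r,n)=\Omega(\log\log n)$ for $r\geq 3$. Janzer and Sudakov \cite{JS23} proved that, for fixed $r$, this lower bound has the right order. The dependence on $r$ was then found by Chakraborti, Janzer, Methuku and Montgomery \cite{CJMM}, whose main results (Theorems~1.4 and~1.5 there) are as follows. In both, $C$ is an absolute constant.

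\begin{theorem}[Chakraborti--Janzer--Methuku--Montgomery \cite{CJMM}]\label{thm:small}
Let $r,n\geq 3$ be integers. If an $n$-vertex graph has average degree at least $Cr^2\log\log n$, then it has an $r$-regular subgraph.
\end{theorem}

\begin{theorem}[Chakraborti--Janzer--Methuku--Montgomery \cite{CJMM}]\label{thm:large}
Let $r,n$ be integers with $1\leq r\leq n/2$. If an $n$-vertex graph has average degree at least $Cr\log(n/r)$, then it has an $r$-regular subgraph.
\end{theorem}

They also showed that Theorem~\ref{thm:large} is tight for $r\geq\frac12\log n$, and that $d(r,n)=\Omega(r^2\log(\frac{\log n}{r}))$ for $3\leq r\leq\frac12\log n$ (see \cite[Propositions~1.6 and~1.7]{CJMM}). The last bound matches Theorem~\ref{thm:small} unless $r=(\log n)^{1-o(1)}$, and they conjectured that it is correct throughout its range \cite[Conjecture~6.1]{CJMM}.

The purpose of this paper is to give an elementary proof of Theorems~\ref{thm:small} and~\ref{thm:large}. We obtain both from a single stronger statement, in which the maximum degree takes the place of the number of vertices.

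\begin{theorem}\label{thm:main}
Let $r$ be a positive integer and let $\Delta\geq 2r$. If a graph has maximum degree at most $\Delta$ and average degree at least
\[
10^7\,r^2\log\left(1+\frac{\log(\Delta/r)}{r}\right),
\]
then it has an $r$-regular subgraph.
\end{theorem}

Taking $\Delta=n$ also proves the conjecture.

\begin{corollary}\label{cor:conj}
There is an absolute constant $C$ such that, for all integers $r,n$ with $1\leq r\leq\frac12\log n$, average degree at least $Cr^2\log(\frac{\log n}{r})$ forces an $r$-regular subgraph in an $n$-vertex graph.
\end{corollary}

In view of the lower bounds in \cite{CJMM}, the order of $d(r,n)$ is now known for all $3\leq r\leq n/2$:
\begin{itemize}
\item if $r\leq\frac12\log n$, then $d(r,n)=\Theta(r^2\log(\frac{\log n}{r}))$, and
\item if $r\geq\frac12\log n$, then $d(r,n)=\Theta(r\log(n/r))$.
\end{itemize}

\subsection{Almost-regular graphs}

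The central step in \cite{CJMM} concerns graphs whose maximum degree is at most $\lambda$ times their average degree $d$. Theorem~1.13 there, which has since been applied by Sivashankar \cite{Siv26}, finds in such a graph an $r$-regular subgraph for each $r\leq c(\lambda)d$. It is proved by deleting vertices and edges at random over many rounds, until the average and maximum degree differ by a constant, and then applying the theorem of Alon, Friedland and Kalai. To reach Theorem~\ref{thm:small}, this is combined with a lemma from \cite{JS23} on almost-biregular graphs and with Rao's version \cite{Rao20} of the sunflower lemma of Alweiss, Lovett, Wu and Zhang \cite{ALWZ21}.

We prove the following explicit form of the central step by counting the matchings of one suitable size in two ways.

\begin{theorem}\label{thm:almost}
Let $\lambda\geq1$ and $d>0$. A graph with average degree $d$ and maximum degree at most $\lambda d$ has an $r$-regular subgraph for each positive integer $r\leq d/(100\lambda)$.
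\end{theorem}

The link between matchings and regular subgraphs is Lemma~\ref{lem:perfect}, which bounds the number of perfect matchings in a bipartite graph with no $r$-regular subgraph. It is the only place where we construct a regular subgraph, and everything after it is a greedy choice or a count.

Several ideas in the proof come from earlier work. Counting matchings greedily and grouping them by the vertices they cover is the strategy used for hypergraphs by Kim \cite{Kim16}, by Janzer, Sudakov and Tomon \cite[Section~5]{JST22}, and in \cite[Section~3]{CJMM}. In the last two of these, the count is fed into the sunflower lemma, as is a count of subgraphs in recent work of Hunter, Janzer, Janzer and Sudakov \cite{HJJS26}. We use this strategy in Lemmas~\ref{lem:edges} and~\ref{lem:fast}, but with different endings. The induction in Lemma~\ref{lem:perfect} is the reduction to families with no popular element, familiar from Erd\H os and Rado \cite{ER60} and from \cite{ALWZ21}, and it is followed by the standard proof that flows can be made integral. The union bound in Lemma~\ref{lem:fast} is in the spirit of the container argument of Kleitman and Winston \cite{KW82}. Finally, nested vertex sets were used for this problem by Pyber \cite{Pyb85}, and scales whose logarithms grow by a factor of $1+\Theta(1/r)$ appear in \cite{JS23} and \cite{CJMM}.

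\subsection{Preliminaries and notation}

\textbf{Standard facts.} Every graph has a spanning bipartite subgraph with at least half of its edges, and every graph with average degree $d$ has a subgraph with minimum degree at least $d/2$. We also use the estimate $\binom ab\leq(\ee a/b)^b$, where $\ee$ is Euler's number. The proofs rely on no results from the papers discussed above.

\medskip
\noindent\textbf{Notation.} Graphs are finite and simple, and $e(H)$ is the number of edges of $H$. Throughout, $r$ is a positive integer, and an $r$-regular subgraph is required to have at least one vertex. We write $\log$ for $\log_2$ and $[t]$ for $\{1,\dots,t\}$. We have not optimised the constants.

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:almost} contains the two lemmas on matchings and the proof of Theorem~\ref{thm:almost}. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorems~\ref{thm:small} and~\ref{thm:large} and Corollary~\ref{cor:conj} are read off from it in Section~\ref{sec:deduce}. We close with two remarks in Section~\ref{sec:conclusion}.

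\section{Regular subgraphs in almost-regular graphs}\label{sec:almost}

Our key observation is the following.

\begin{lemma}\label{lem:perfect}
Let $H$ be a bipartite graph with both parts of size $t\geq1$ and with no $r$-regular subgraph. Then $H$ has at most $r^t$ perfect matchings.
\end{lemma}

The point is that in a smallest counterexample no edge lies in more than a $1/r$ proportion of the perfect matchings. Averaging over the perfect matchings then gives a fractional $r$-regular subgraph, which can be rounded because $H$ is bipartite.

\begin{proof}
We use induction on $t$, the case $t=1$ being clear. Let $t\geq2$, and suppose that $H$ has $N>r^t$ perfect matchings. For an edge $f$, let $N_f$ be the number of them that contain $f$. Applying the induction hypothesis to $H$ with both ends of $f$ removed gives $N_f\leq r^{t-1}<N/r$. Hence the weights $w(f)=rN_f/N$ lie in $[0,1]$. Each perfect matching has exactly one edge at each vertex, so
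\begin{equation}\label{eq:sum}
\sum_{f\ni v}w(f)=r\qquad\text{for every } v\in V(H).
\end{equation}

Among all functions $w:E(H)\to[0,1]$ satisfying \eqref{eq:sum}, take one with the fewest edges of non-integer weight. As $r$ is an integer, no vertex meets exactly one such edge. So, if there are any such edges, then some of them form a cycle, and this cycle has even length. Alternately add and subtract $\eps$ along the cycle, with $\eps>0$ as large as possible subject to all weights staying in $[0,1]$. This preserves \eqref{eq:sum} and makes another weight an integer, contrary to the choice of $w$. Thus all weights are $0$ or $1$. The edges of weight $1$ now form an $r$-regular subgraph of $H$, a contradiction.
\end{proof}

Comparing this with a greedy count of matchings gives a bound on the number of edges.

\begin{lemma}\label{lem:edges}
Let $H$ be a bipartite graph with parts $X$ and $Y$, with maximum degree at most $\Delta$ and with no $r$-regular subgraph. Then $e(H)^2\leq 22r\Delta|X||Y|$.
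\end{lemma}

\begin{proof}
We may assume that $m=e(H)$ is positive. Let $t=\lceil m/(4\Delta)\rceil$, and count the sequences of $t$ pairwise disjoint edges in $H$. The ends of any $t-1$ or fewer edges are incident with at most $2\Delta(t-1)<m/2$ edges. Choosing the edges one at a time, we therefore find at least $(m/2)^t$ sequences.

On the other hand, a sequence is determined by the ordered list of its $t$ ends in $X$, the set of its $t$ ends in $Y$, and a perfect matching of $H$ between the two. By Lemma~\ref{lem:perfect},
\[
\left(\frac m2\right)^t\leq |X|^t\binom{|Y|}{t}r^t\leq\left(\frac{\ee r|X||Y|}{t}\right)^t.
\]
Taking $t$-th roots and using $t\geq m/(4\Delta)$, we get $m^2\leq 8\ee r\Delta|X||Y|\leq22r\Delta|X||Y|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:almost}]
Suppose that the graph has $n$ vertices and no $r$-regular subgraph. Take a spanning bipartite subgraph with at least $dn/4$ edges. Its parts satisfy $|X||Y|\leq n^2/4$, so Lemma~\ref{lem:edges} gives $(dn/4)^2\leq 22r\lambda d\cdot n^2/4$. Hence $r\geq d/(88\lambda)>d/(100\lambda)$.
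\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Throughout this section, $s=100r$ and $G$ is a bipartite graph with parts $A$ and $B$ which has no $r$-regular subgraph.

We will construct sets $B=U_0\supset U_1\supset\cdots$ such that a positive proportion of the vertices in $A$ have fewer than $2s$ neighbours in every layer $U_i\setminus U_{i+1}$. The minimum degree of $G$ is then controlled by the number of layers, so we want the sets $U_i$ to shrink quickly. Each layer comes from one of the following two lemmas.

\begin{lemma}\label{lem:slow}
For every $U\subset B$, there are sets $S\subset A$ and $W\subset U$ with $|S|\leq|U|/4$ and $|W|\leq|U|/4$ such that each vertex in $A\setminus S$ has fewer than $s$ neighbours in $U\setminus W$.
\end{lemma}

\begin{lemma}\label{lem:fast}
For every $U\subset B$ and every real $L\geq1$, there are sets $S\subset A$ and $W\subset U$ with $|S|\leq(3L)^{4s}|U|$ and $|W|\leq|U|/L$ such that each vertex in $A\setminus S$ has fewer than $2s$ neighbours in $U\setminus W$.
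\end{lemma}

The second lemma allows a much smaller $W$ at the price of a larger exceptional set $S$, which we can afford once $U$ is much smaller than $A$. The first is a direct consequence of Lemma~\ref{lem:edges}.

\begin{proof}[Proof of Lemma~\ref{lem:slow}]
Choose $S\subset A$ as large as possible such that $G$ has a subgraph $H$ with parts $S$ and $U$ in which all vertices of $S$ have degree exactly $s$ and all vertices of $U$ have degree at most $s$. (We allow $S=\emptyset$.) Let $W$ consist of the vertices of $U$ with degree $s$ in $H$. A vertex in $A\setminus S$ with at least $s$ neighbours in $U\setminus W$ could be added to $S$, so there is no such vertex.

Since $s|W|\leq e(H)=s|S|$, we have $|W|\leq|S|$. By Lemma~\ref{lem:edges}, $(s|S|)^2\leq22rs|S||U|$, and so $|S|\leq22r|U|/s\leq|U|/4$.
\end{proof}

If Lemma~\ref{lem:fast} fails, then we can pick stars with disjoint sets of leaves in $U$ at random, with very many options for each centre. However, by Lemma~\ref{lem:slow}, the union of the leaves determines a small set which contains half of the centres. There are too few possible unions for this to happen every time.

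\begin{proof}[Proof of Lemma~\ref{lem:fast}]
We may assume that $U\neq\emptyset$. Let $N=(3L)^{4s}|U|$ and $t=\lceil|U|/(2sL)\rceil$, and suppose that the lemma is false. Then, for every $W\subset U$ with $|W|\leq|U|/L$, more than $N$ vertices of $A$ have at least $2s$ neighbours in $U\setminus W$.

Fix an ordering of $U$. For $i=1,\dots,t$ in turn, choose $a_i\in A$ uniformly at random from the vertices with at least $2s$ neighbours in $U\setminus(T_1\cup\dots\cup T_{i-1})$, and let $T_i$ consist of the first $2s$ of these neighbours. (The vertices $a_i$ need not be distinct.) As $|T_1\cup\dots\cup T_{i-1}|\leq2s(t-1)<|U|/L$, there are always more than $N$ options for $a_i$.

For each $V\subset U$ of size $2st$, fix in advance sets $S_V\subset A$ and $W_V\subset V$ given by Lemma~\ref{lem:slow} applied to $V$. In particular, $|S_V|\leq|U|/4$ and $|W_V|\leq st/2$. For each such $V$ and each $I\subset[t]$ with $|I|\geq t/2$, let $\mathcal E_{V,I}$ be the event that $a_i\in S_V$ for all $i\in I$. Whatever the earlier choices were, $a_i$ lies in the fixed set $S_V$ with conditional probability at most $|U|/(4N)<1$. Hence
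\begin{equation}\label{eq:prob}
\mathbb P(\mathcal E_{V,I})\leq\left(\frac{|U|}{4N}\right)^{t/2}=2^{-t}(3L)^{-2st}.
\end{equation}

We claim that one of these events always occurs. Given any outcome, take $V=T_1\cup\dots\cup T_t$. If $a_i\notin S_V$, then $a_i$ has fewer than $s$ neighbours in $V\setminus W_V$, so more than $s$ vertices of $T_i$ lie in $W_V$. The sets $T_i$ are disjoint and $|W_V|\leq st/2$, so this holds for at most $t/2$ values of $i$. Thus $\mathcal E_{V,I}$ occurs, where $I$ is the set of the remaining values.

Since $2st\geq|U|/L$, there are $\binom{|U|}{2st}\leq(\ee L)^{2st}$ choices for $V$, and there are at most $2^t$ choices for $I$. By \eqref{eq:prob} and the union bound,
\[
1\leq(\ee L)^{2st}\cdot2^t\cdot2^{-t}(3L)^{-2st}=(\ee/3)^{2st}<1,
\]
a contradiction.
\end{proof}

It remains to apply the two lemmas repeatedly and count the layers.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
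Consider a graph with average degree $d>0$, maximum degree at most $\Delta$ and no $r$-regular subgraph. Let $G$ be a bipartite subgraph with minimum degree at least $d/4$, and label its parts $A$ and $B$ so that $|A|\geq|B|$. Let $K=32s$, and define $u_0=0$ and $u_{i+1}=u_i+1+u_i/K$ for $i\geq0$. Then
\[
u_i=K\big((1+1/K)^i-1\big)\qquad\text{and}\qquad u_i\geq i.
\]

\noindent\emph{Claim.} There are sets $B=U_0\supset U_1\supset\cdots$ and $S_0,S_1,\ldots\subset A$ such that, for every $i\geq0$, we have $|U_i|\leq2^{-u_i}|A|$ and $|S_i|\leq\frac14\cdot2^{-u_i/2}|A|$, and each vertex in $A\setminus S_i$ has fewer than $2s$ neighbours in $U_i\setminus U_{i+1}$.

\medskip
\noindent\emph{Proof of Claim.} We have $|U_0|\leq|A|$. Given $U_i$ with $|U_i|\leq2^{-u_i}|A|$, let $L=2^{u_{i+1}-u_i}=2^{1+u_i/K}$. It is enough to find a suitable $S_i$ together with a set $U_{i+1}\subset U_i$ of size at most $|U_i|/L$.

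If $u_i\leq K$, then $L\leq4$, and we take $S_i$ and $U_{i+1}$ to be the sets $S$ and $W$ given by Lemma~\ref{lem:slow} for $U=U_i$. These have the required properties. If $u_i>K$, then we use Lemma~\ref{lem:fast} instead. In this case $6^{4s}\leq\frac14\cdot8^{4s}=\frac14\cdot2^{3K/8}\leq\frac14\cdot2^{3u_i/8}$, and so
\[
|S_i|\leq(3L)^{4s}|U_i|=6^{4s}\cdot2^{u_i/8}|U_i|\leq\tfrac14\cdot2^{u_i/2}|U_i|\leq\tfrac14\cdot2^{-u_i/2}|A|,
\]
as needed.\hfill$\boxdot$

\medskip
Let $x=\log(\Delta/r)\geq1$ and $\ell=\lceil K\log(1+x/K)\rceil$. As $(1+1/K)^K\geq2$, we have $(1+1/K)^\ell\geq1+x/K$, that is, $u_\ell\geq x$. Hence $|U_\ell|\leq r|A|/\Delta$, and at most $r|A|$ edges of $G$ meet $U_\ell$. Moreover,
\[
\sum_{i\geq0}|S_i|\leq\frac{|A|}4\sum_{i\geq0}2^{-i/2}<\frac78|A|.
\]
So more than $|A|/8$ vertices of $A$ lie in no $S_i$, and one of them has at most $8r$ neighbours in $U_\ell$. This vertex has fewer than $2s$ neighbours in each of the $\ell$ layers that make up $B\setminus U_\ell$. Therefore $d/4\leq2s\ell+8r\leq3s\ell$.

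Finally, $K\log(1+x/K)\geq K\log(1+1/K)\geq1$, so $\ell\leq2K\log(1+x/K)$. As $s=100r$ and $K=3200r$, we conclude that
\[
d\leq24sK\log\left(1+\frac xK\right)<10^7\,r^2\log\left(1+\frac xr\right).\qedhere
\]
\end{proof}

\section{Proofs of Theorems~\ref{thm:small} and~\ref{thm:large} and Corollary~\ref{cor:conj}}\label{sec:deduce}

In each case we take $C=2\cdot10^7$ and apply Theorem~\ref{thm:main} with $\Delta=n$. We only have to check that $n\geq2r$ and to bound the quantity $Q=\log(1+\frac1r\log(n/r))$.

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Since $n\geq3$, we have $\log n>3/2$ and $\log\log n>1/2$. The average degree is less than $n$, so $n>Cr^2/2\geq2r$. As $r\geq3$, we have $Q\leq\log(1+\frac13\log n)\leq\log\log n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:large}]
Here $n\geq2r$ by assumption. Since $\log(1+y)\leq2y$ for $y\geq0$, we have $r^2Q\leq2r\log(n/r)$.
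\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
Here $n\geq4^r\geq2r$. With $y=\frac{\log n}{r}\geq2$, we have $Q\leq\log(1+y)\leq2\log y$.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

Lemma~\ref{lem:perfect} has a converse up to a constant factor in the degree. By the van der Waerden bound for permanents, proved by Egorychev \cite{Ego81} and Falikman \cite{Fal81}, an $r$-regular bipartite graph with parts of size $t$ has at least $r^tt!/t^t\geq(r/\ee)^t$ perfect matchings. Let $G$ be a bipartite graph with at least one edge, and let $\rho$ be the largest degree of a regular subgraph of $G$. Writing $\operatorname{pm}$ for the number of perfect matchings, we obtain
\[
\rho/\ee\;\leq\;\max_{X,Y}\ \operatorname{pm}(G[X,Y])^{1/|X|}\;\leq\;\rho+1,
\]
where $X$ and $Y$ range over non-empty subsets of equal size of the two parts. So, up to a constant factor, nothing is lost by passing from regular subgraphs to perfect matchings.

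\medskip
\noindent\textbf{Hypergraphs.} Conjecture~6.2 in \cite{CJMM} predicts that almost-regular linear hypergraphs of fixed uniformity also contain regular subhypergraphs whose degree is linear in the average degree. The induction and averaging in Lemma~\ref{lem:perfect} still make sense for hypergraphs, but the rounding along even cycles does not, and our argument leaves this conjecture open.

\end{document}
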